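\documentclass[a4paper,12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\U{\mathbb U}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\X{\mathcal X}
\def\HH{\mathfrak H}
\def\Mb{\overline{M}}
\def\taut{\mathsf{taut}}
\def\aj{\mathrm{aj}}
\def\av{\mathrm{av}}
\def\tr{\mathrm{tr}}
\def\Sp{\mathrm{Sp}}
\def\LG{\mathrm{LG}}
\def\codim{\mathrm{codim}\,}
\newcommand{\Rem}{\vspace{6pt}\noindent{\bf Remark:} }

\begin{document}
\title{The $\lambda_g$ pairing and the homomorphism conjecture for the moduli
space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Integration against the top Hodge class $\lambda_g$ defines a projection from
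the Chow ring of $\A_g$ onto its tautological subring. We prove the conjecture
that this projection is a ring homomorphism. The proof applies to every
cohomology class of a smooth compactification, at every level and on every fiber
power of the universal abelian variety. It shows that the product of such a
class with $\lambda_g$ is always tautological. We then deduce that the
$\lambda_g$ integrals on the moduli space of curves, with an arbitrary cycle
inserted through an Abel--Jacobi map, reduce to Hodge integrals. Finally, we
prove a B\'ezout theorem for the noncompact space $\A_g$: Hodge generic
subvarieties have a common point whenever their codimensions add up to at most
$g(g-1)/2$.
\end{abstract}

\section{Introduction}
Let $\E$ be the Hodge bundle over the moduli space $\Mb_{g,n}$ of stable pointed
curves, let $\lambda_j=c_j(\E)$, and let $\psi_i$ be the cotangent line classes.
The linear Hodge integrals
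$$\left<\lambda_j\tau_{d_1}\dots\tau_{d_n}\right>
=\int_{\Mb_{g,n}}\lambda_j\psi_1^{d_1}\dots\psi_n^{d_n}$$
obey explicit Virasoro constraints, which Guo and Wang showed to be equivalent,
together with the dilaton equation, to the polynomial recursion \cite{GW}. In the
top case $j=g$ there is a closed formula,
$$\left<\lambda_g\tau_{d_1}\dots\tau_{d_n}\right>
=\binom{2g-3+n}{d_1,\dots,d_n}\left<\lambda_g\tau_{2g-2}\right>,$$
which was derived from the Virasoro conjecture in \cite{GP} and proved in
\cite{FP2}. The class $\lambda_g$ vanishes on the complement of the locus
$M_{g,n}^{ct}$ of curves of compact type. This locus maps properly to the moduli
space $\A_g$ of principally polarized abelian varieties. So any cycle on $\A_g$
can be inserted in a $\lambda_g$ integral. Such insertions occur, for example, in
the Gromov--Witten theory of the Hilbert scheme of points of $\C^2$ \cite{IPT}.
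It is natural to ask whether they produce anything beyond Hodge integrals. We
show that they do not.

Fix $g\geq1$, $N\geq 1$ and $s\geq0$. Let $\A_g(N)$ be the quotient of the Siegel
space by the principal congruence subgroup of level $N$, regarded as a stack if
$N\leq 2$. Let $\X$ be the $s$-fold fiber power of the universal abelian variety
over it, so that $\X=\A_g(N)$ for $s=0$. Choose a smooth compactification
$\overline\X$ which maps to a toroidal compactification of $\A_g(N)$. The Hodge
bundle extends to $\overline\X$. The {\bf pure cohomology} $PH^*(\X)$ is the image
of $H^*(\overline\X,\Q)$ in $H^*(\X,\Q)$. It is independent of $\overline\X$ and
contains the classes of all algebraic cycles. For $x\in PH^*(\X)$ we write
$\overline x$ for any extension to $\overline\X$, and we put
\begin{equation}\label{eps}
\epsilon(x)=\int_{\overline\X}\overline x\cdot\lambda_g .
\end{equation}
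This number does not depend on the choices \cite{CMOP}.

The {\bf tautological ring} $RH^*(\X)\subset PH^*(\X)$ is generated by the
$\lambda_j$ and by the theta and Poincar\'e divisor classes, normalized along the
zero section. The pairing $\epsilon(xy)$ is perfect on it. Hence there is a
unique linear map, the {\bf tautological projection},
$$\taut:PH^*(\X)\to RH^*(\X),\qquad
\epsilon(\taut(x)\,t)=\epsilon(x\,t)\quad\mbox{for all }t\in RH^*(\X).$$
For $N=1$ the tautological subring of the Chow ring maps isomorphically onto
$RH^*(\X)$. The composition of $\taut$ with the cycle map is then the projection
introduced by Canning, Molcho, Oprea and Pandharipande for $s=0$ \cite{CMOP}, and
extended to all $s$ in \cite{CDF}. The {\bf homomorphism conjecture} (see
\cite{IL}, \cite{CDF}) states that the projection
$CH^*(\A_g)\to R^*(\A_g)$ respects products. Our main result proves it in a
stronger form.

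\begin{Thm}\label{main}
Let $g$, $N$ and $s$ be arbitrary, and let $x,y\in PH^*(\X)$.
\begin{enumerate}[(a)]
\item We have
\begin{equation}\label{hom}
\taut(xy)=\taut(x)\,\taut(y).
\end{equation}
In particular, $\taut:CH^*(\A_g)\to R^*(\A_g)$ is a homomorphism of
$\Q$-algebras.
\item In $H^*(\overline\X,\Q)$ we have
\begin{equation}\label{kill}
\lambda_g\cdot\overline x=\lambda_g\cdot\overline{\taut(x)} .
\end{equation}
Thus $H^*(\overline\X,\Q)/\mathrm{Ann}(\lambda_g)\cong RH^*(\X)$.
\end{enumerate}
\end{Thm}

The proof is given in Sect.~\ref{Sec31}. The Chern form of $\lambda_g$ is the
average of the leaves of a foliation by Siegel spaces of genus $g-1$. There is a
flow which permutes these leaves isometrically. It acts trivially on cohomology,
and it is mixing. These two properties allow us to replace a closed form by its
mean value in any integral against $\lambda_g$.

Our first application concerns curves. Let $g\geq2$. An integer $s\times n$
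matrix $(a_{ij})$ with zero row sums defines an {\bf Abel--Jacobi map}
$$\aj:M_{g,n}^{ct}\to\X,\qquad
(C,p_1,\dots,p_n)\mapsto\Big(\mathrm{Jac}(C),\ \sum_ja_{1j}p_j,\ \dots,\
\sum_ja_{sj}p_j\Big),$$
where $N=1$. For $s=0$ it is the Torelli map.

\begin{Cor}\label{curves}
For every $x\in PH^*(\X)$ we have
$$\lambda_g\cdot\overline{\aj^*x}=\lambda_g\cdot\overline{\aj^*\taut(x)}
\qquad\mbox{in }H^*(\Mb_{g,n},\Q),$$
where the bars denote arbitrary extensions. In particular:
\begin{enumerate}[(a)]
\item The integrals
$\int_{\Mb_{g,n}}\lambda_g\,\overline{\aj^*x}\,\psi_1^{d_1}\dots\psi_n^{d_n}$ are
determined by $\taut(x)$ and Hodge integrals.
\item If $x$ is an algebraic cycle and $\aj^*x$ is tautological, then
$\aj^*(x-\taut(x))$ lies in the kernel of the $\lambda_g$ pairing on
$R^*(M_{g,n}^{ct})$.
\end{enumerate}
\end{Cor}

We prove this in Sect.~\ref{Sec32}. Hodge integrals are in turn computed from the
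Virasoro constraints of the Kontsevich--Witten tau-function by Mumford's formula
\cite{FP1}.

Let us compare these results with earlier work. The ring $R^*(\A_g)$ was
determined by van der Geer \cite{vdG}. The existence of non-tautological cycles
on $\A_g$ was shown by Canning, Oprea and Pandharipande \cite{COP}. As far as we
know, Eq.~\eqref{hom} had been established only for particular pairs of cycles.
These are built from product loci, Noether--Lefschetz loci and the Torelli locus,
and the proofs use excess intersection theory and Gromov--Witten theory
\cite{COP}, \cite{IL}, \cite{CDF}. Statement (b) of Corollary~\ref{curves} was
proved for the Torelli pullback of $\A_1\times\A_{g-1}$ in \cite{COP}, and it is
conjectured for Abel--Jacobi pullbacks of generalized product cycles in
\cite{CDF}. For curves, the Hodge pairings are known to be degenerate in general,
both on compact type \cite{Pe}, \cite{CLS} and on $M_g$ \cite{Pi}. For abelian
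varieties, Theorem~\ref{main} says that the tautological ring is exactly the part
of the cohomology which the pairing detects.

Our second application is geometric. A point of $\A_g(N)$ is {\bf Hodge generic}
if its Mumford--Tate group is $\mathrm{GSp}_{2g}$. By a subvariety we always mean
an irreducible closed one. It is called Hodge generic if it contains a Hodge
generic point, or equivalently if it lies in no proper special subvariety. Put
$$e=\frac{g(g-1)}{2}=\dim\A_g-g .$$
The next theorem shows that, in codimension up to $e$, such subvarieties behave
like subvarieties of a projective space.

\begin{Thm}\label{bezout}
\begin{enumerate}[(a)]
\item Let $Y_0,\dots,Y_r$ be subvarieties of $\A_g(N)$ with
$\sum_i\codim Y_i\leq e$. Assume that $Y_1,\dots,Y_r$ are Hodge generic, and that
$Y_0$ is Hodge generic or has codimension less than $g$. Then
$Y_0\cap\dots\cap Y_r\neq\emptyset$.
\item Let $Y\subset\A_g$ be Hodge generic with $2\,\codim Y\leq e$. Then its
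inverse image in $\A_g(N)$ is connected for every $N$. If $Y$ is normal, its
monodromy group surjects onto $\Sp_{2g}(\Z/N)$ for every $N$.
\item Let $N\geq3$, and let $Y\subset\A_g(N)$ be smooth and Hodge generic with
$2\,\codim Y<e$. Then a smooth compactification of $Y$ has no nonzero
holomorphic $1$-form.
\end{enumerate}
\end{Thm}

Intersections of this kind are known to exist after one of the subvarieties is
moved by a suitable Hecke correspondence; see \cite{TT}, \cite{ES}, and \cite{Ve}
for compact quotients. In Theorem~\ref{bezout} nothing is moved. Taking for $Y_0$
the Torelli locus, which is Hodge generic of dimension $3g-3$, or the locus of
products, which has codimension $g-1$, we obtain the following.

\begin{Cor}\label{jac}
Let $g\geq2$ and let $Y\subset\A_g$ be a Hodge generic subvariety. If
$\codim Y\leq 2g-3$, then $Y$ contains the Jacobian of a curve of compact type.
If $\dim Y\geq2g-1$, then $Y$ contains the product of an elliptic curve and a
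principally polarized abelian variety of dimension $g-1$.
\end{Cor}

Theorem~\ref{bezout} is proved in Sect.~\ref{Sec4}, by combining
Theorem~\ref{main} with Schubert calculus and the Ax--Schanuel theorem. This use
of the Ax--Schanuel theorem follows \cite{ES} and \cite{GMST}. In
Sect.~\ref{Sec2} we express the pairing by differential forms. Two technical
lemmas are proved in the Appendix.

\section{The Hodge classes and their representatives}\label{Sec2}
Pullback to a higher level is an injective ring homomorphism. It preserves pure
classes, maps the tautological ring onto the tautological ring, and multiplies
$\epsilon$ by the degree of the covering. So we assume from now on that
$N\geq3$. Differential forms have complex coefficients.

Let $V=\R^{2g}$ with its standard symplectic form $\omega$ and lattice
$\Lambda=\Z^{2g}$. Let $G=\Sp_{2g}(\R)$ and $K=\mathrm U(g)$, with Cartan
decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The Siegel space
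$\HH_g=G/K$ is the space of complex structures $J$ on $V$ which preserve $\omega$
and for which $|v|_J^2=\omega(v,Jv)$ is positive definite. We write $o$ for its
base point, and
$$A=\A_g(N)=\Gamma\backslash\HH_g .$$
With the invariant metric, $A$ is complete and has finite volume. We fix a smooth
projective toroidal compactification $\overline A$ with normal crossing boundary,
and we may assume that $\overline\X$ maps to it. We will use Gaffney's form of
Stokes' theorem \cite{Ga}: on a complete oriented Riemannian manifold,
\begin{equation}\label{stokes}
\int d\beta=0\qquad\mbox{whenever $\beta$ and $d\beta$ are integrable.}
\end{equation}

Let $c_j$ be the Chern forms of $\E$ with the Hodge metric. They are
$G$-invariant. The space $\HH_g$ is an open subset of the Lagrangian Grassmannian
$\LG_g$, on which the compact form $G^c$ of $G$ acts transitively. Evaluation at
$o$ identifies the following three algebras:
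\begin{equation}\label{dual}
\{G\mbox{-invariant forms on }\HH_g\}\cong(\Lambda^*\mathfrak p_\C^*)^K
\cong\{G^c\mbox{-invariant forms on }\LG_g\}.
\end{equation}
All these forms are closed, and the last algebra is $H^*(\LG_g,\C)$. The form
$c_j$ corresponds to the Chern class $\sigma_j$ of the dual tautological bundle,
and these classes generate. The Lagrangian subspaces containing a given nonzero
vector form a copy of $\LG_{g-1}$. It is the transverse zero locus of a section
of the dual tautological bundle. Hence
\begin{equation}\label{zero}
\int_{\LG_g}\xi\,\sigma_g=\int_{\LG_{g-1}}\xi,\qquad
H^*(\LG_g)/(\sigma_g)=H^*(\LG_{g-1}).
\end{equation}

The first lemma is a quantitative form of the vanishing of $\lambda_g$ on the
boundary. We prove it in Appendix A.1.

\begin{Lem}\label{compact}
There is a smooth form $\phi$ on $A$, bounded in the invariant metric, such that
$\chi=c_g-d\phi$ has compact support. The extension of $\chi$ by zero represents
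$\lambda_g$ on $\overline A$.
\end{Lem}

A finite dimensional representation $U$ of $G$ gives a flat bundle $\U$ on $A$.
Fix a $K$-invariant norm on $U$. The norm of $u$ at the point $hK$ is defined to
be $|h^{-1}u|$. So we can speak of square-integrable $\U$-valued forms. Take
$$U=\Lambda^*\big((V^{\oplus s})^*\big)\otimes\C,$$
and let $\tr:U\to\C$ be integration over the fiber of $\X\to A$. Using the forms
on $\X$ which are translation invariant along the fibers, we get an isomorphism
of algebras $H^*(\X,\C)=H^*(A,\U)$. The next lemma is a consequence of Zucker's
conjecture, proved in \cite{Lo} and \cite{SS}. We give the deduction in
Appendix A.2.

\begin{Lem}\label{L2}
Every class in $PH^*(\X)$ is represented by a smooth closed square-integrable
$\U$-valued form on $A$.
\end{Lem}

Let $x,y\in PH^*(\X)$ be represented by such forms $\eta,\eta'$. By
Lemma~\ref{compact} we have $\epsilon(xy)=\int_A\tr(\eta\wedge\eta')\wedge\chi$.
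The form $\tr(\eta\wedge\eta')$ is closed and integrable, while $\phi$ and $d\phi$
are bounded. So Eq.~\eqref{stokes} gives
\begin{equation}\label{pairing}
\epsilon(xy)=\int_A\tr(\eta\wedge\eta')\wedge c_g .
\end{equation}

We close this section by describing the tautological ring in these terms. This
description is well known.

\begin{Prop}\label{tautring}
The classes of the closed $G$-invariant $\U$-valued forms are exactly the
elements of $RH^*(\X)\otimes\C$, and the pairing is perfect on this ring. For
$s=0$ it is isomorphic to $H^*(\LG_{g-1},\C)$, and $\epsilon$ is a positive
multiple of $\int_{\LG_{g-1}}$.
\end{Prop}
\begin{proof}
The invariant forms compute the relative Lie algebra cohomology
$H^*(\mathfrak g,K;U)$. This cohomology vanishes for every nontrivial irreducible
finite dimensional representation \cite[I.4.1]{BW}. So it equals
$H^*(\LG_g,\C)\otimes U^G$. By the first fundamental theorem of invariant theory,
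$U^G$ is generated by its elements of degree two. These are spanned by the theta
and Poincar\'e classes. This proves the first assertion.

Since $\lambda_g=0$ on $A$ \cite{vdG}, the ring is a quotient of
$H^*(\LG_{g-1},\C)\otimes U^G$. By Eqs.~\eqref{pairing} and \eqref{zero}, the
functional $\epsilon$ is a positive multiple of $\int_{\LG_{g-1}}\otimes\,\tr$. The
associated pairing is perfect on both factors. So the quotient map is an
isomorphism.
\end{proof}

\section{The $\lambda_g$ pairing}\label{Sec3}
Let $dh$ be the invariant probability measure on $\Gamma\backslash G$. Let $U$ be
a finite dimensional representation of $G$, and let $\eta$ be an integrable
$\U$-valued $k$-form on $A$. Its pullback $\widetilde\eta$ to $G$ is a $U$-valued
form. For $Z_1,\dots,Z_k\in\mathfrak g$, regarded as left invariant vector
fields, the {\bf coefficient}
\begin{equation}\label{coef}
h\mapsto h^{-1}\,\widetilde\eta_h(Z_1,\dots,Z_k)
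\end{equation}
is a $U$-valued function on $\Gamma\backslash G$. The form is square-integrable if
and only if all its coefficients are. It is $G$-invariant if and only if they are
constant. Replacing each coefficient by its mean value, we obtain an invariant
form $\av(\eta)$.

If $\xi$ is an invariant form with values in the dual bundle $\U^*$, then
$$\int_A\left<\xi\wedge\eta\right>=\int_A\left<\xi\wedge\av(\eta)\right>.$$
Suppose that $\eta$ is closed, and take $\xi=d\xi'$ with $\xi'$ invariant. The left
side vanishes by Eq.~\eqref{stokes}. So
$\int_A\left<\xi'\wedge d\,\av(\eta)\right>=0$ for every invariant $\xi'$. The
pairing between invariant forms of complementary degrees is perfect. Therefore
$\av(\eta)$ is closed.

\subsection{Proof of Theorem \ref{main}}\label{Sec31}
Write $V=\R^2\oplus\R^{2g-2}$ as a sum of symplectic subspaces stable under the
complex structure $o$. Let
$$H=\Sp_{2g-2}(\R),\qquad K_H=K\cap H,\qquad a_t=\mathrm{diag}(e^t,e^{-t}),$$
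where $H$ acts on the second summand and $a_t$ acts on the first. Then $a_t$
commutes with $H$. Let $Z_1,\dots,Z_m$ be a basis of
$\mathfrak p\cap\mathfrak h$, where $m=g(g-1)$. Consider
$$\pi:S=\Gamma\backslash G/K_H\longrightarrow A .$$
The fibers of $\pi$ are compact. We give $S$ a metric induced by a $G$-invariant
metric on $G/K_H$. It is complete and has finite volume.

Both $G$ and $H$ are unimodular, so $G/H$ has an invariant volume form. Its
pullback to $G/K_H$ descends to a closed bounded form $\Omega$ on $S$. This is a
transverse volume form for the foliation of $S$ by the orbits of $H$. We
normalize it so that, for every integrable $m$-form $\zeta$ on $S$,
\begin{equation}\label{leaf}
\int_S\zeta\wedge\Omega=\int_{\Gamma\backslash G}\zeta(Z_1,\dots,Z_m)\,dh .
\end{equation}

\begin{Lem}\label{average}
There is a constant $b\neq0$ such that, for every integrable $m$-form $\xi$ on
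$A$,
$$\int_A\xi\wedge c_g=b\int_S\pi^*\xi\wedge\Omega .$$
\end{Lem}
\begin{proof}
Neither integral changes when $\xi$ is replaced by $\av(\xi)$. So we may assume
that $\xi$ is invariant, and regard it as a form on $\LG_g$ by \eqref{dual}. The
left side is then a fixed nonzero multiple of $\int_{\LG_g}\xi\,\sigma_g$. The
integral on the right is the value of $\xi$ on $Z_1,\dots,Z_m$ at $o$. These
vectors span the tangent space of the orbit through $o$ of the compact form of
$H$. This orbit is one of the copies of $\LG_{g-1}$ in Eq.~\eqref{zero}. So the
integral on the right is a fixed nonzero multiple of $\int_{\LG_{g-1}}\xi$, and
Eq.~\eqref{zero} finishes the proof.
\end{proof}

The following proposition is the main step.

\begin{Prop}\label{mixing}
Let $U$ be a finite dimensional representation of $G$. Let $\eta$ and $\eta'$ be
smooth closed square-integrable forms on $A$, with values in $\U^*$ and $\U$
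respectively, whose degrees add up to $m$. Then
$$\int_A\left<\eta\wedge\eta'\right>\wedge c_g
=\int_A\left<\av(\eta)\wedge\av(\eta')\right>\wedge c_g .$$
\end{Prop}
\begin{proof}
Right multiplication by $a_t$ defines a flow $\Phi_t$ on $S$. It is generated by a
bounded vector field $X$. We pull back $\U$-valued forms by $\Phi_t$ using the
flat connection. The operators $\Phi_t^*$ are bounded on square-integrable forms,
uniformly for $t$ in a compact set.

Write $U=\bigoplus_jU_j$, where $a_t$ acts on $U_j$ by $e^{jt}$, and let $p_j$ be
the projection onto $U_j$. It commutes with $H$. Hence
$h\mapsto hp_jh^{-1}$ is a function on $G/H$. It defines a bounded endomorphism
$P_j$ of $\pi^*\U$. Since $\Omega$ is pulled back from a form of top degree on
$G/H$, we have
\begin{equation}\label{dP}
dP_j\wedge\Omega=0 .
\end{equation}
Define
$$I_j(t)=\int_S\left<\pi^*\eta\wedge P_j\,\Phi_t^*\pi^*\eta'\right>\wedge\Omega .$$
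By Lemma~\ref{average},
\begin{equation}\label{sumI}
\int_A\left<\eta\wedge\eta'\right>\wedge c_g=b\sum_jI_j(0).
\end{equation}

First we show that $I_j(t)$ does not depend on $t$. As $\eta'$ is closed, Cartan's
formula gives
$$\Phi_t^*\pi^*\eta'-\pi^*\eta'=d\beta_t,\qquad
\beta_t=\int_0^t\Phi_\tau^*\,\iota_X\pi^*\eta'\,d\tau .$$
Both $\beta_t$ and $d\beta_t$ are square-integrable. The forms $\eta$ and $\Omega$
are closed. Together with Eq.~\eqref{dP}, this shows that the integrand of
$I_j(t)-I_j(0)$ is
$$\pm\,d\big(\left<\pi^*\eta\wedge P_j\beta_t\right>\wedge\Omega\big).$$
This form and its displayed primitive are integrable. So $I_j(t)=I_j(0)$ by
Eq.~\eqref{stokes}.

Next we compute $I_j(t)$. For a subset $B\subset\{1,\dots,m\}$, let $f_B$ and
$f'_B$ be the coefficients \eqref{coef} of $\eta$ and $\eta'$ on the vectors $Z_i$,
$i\in B$. These functions are square-integrable. Since $\mathrm{Ad}(a_t)$ fixes
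every $Z_i$, the value at $h$ of the form $\Phi_t^*\pi^*\eta'$ on these vectors is
$$\widetilde\eta{}'_{ha_t}\big((Z_i)_{i\in B}\big)=h\,a_t\,f'_B(ha_t).$$
Applying $P_j$ turns this into $e^{jt}\,h\,p_jf'_B(ha_t)$. By Eq.~\eqref{leaf},
\begin{equation}\label{Ij}
I_j(t)=e^{jt}\sum_{|B|=\deg\eta'}\pm\int_{\Gamma\backslash G}
\left<f_{B^c}(h),\,p_jf'_B(ha_t)\right>dh ,
\end{equation}
where the signs depend only on $B$.

By the Cauchy--Schwarz inequality, the integrals in Eq.~\eqref{Ij} are bounded
independently of $t$. If $j\neq0$, we let $jt\to-\infty$ and find $I_j(0)=0$. For
$j=0$ we use the Howe--Moore theorem \cite{HM}. Since $\Gamma$ is a lattice in the
connected simple group $G$, which has finite center, it gives
$$\lim_{t\to\infty}\int_{\Gamma\backslash G}f(h)f'(ha_t)\,dh
=\int_{\Gamma\backslash G}f\,dh\int_{\Gamma\backslash G}f'\,dh$$
for all square-integrable functions $f,f'$. Therefore
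$$I_0(0)=\sum_B\pm\Big<\int f_{B^c}\,dh,\ p_0\int f'_B\,dh\Big>.$$
So the right side of Eq.~\eqref{sumI} depends only on $\av(\eta)$ and
$\av(\eta')$. These two forms are themselves closed and square-integrable, and
they are their own averages. Applying the same computation to them proves the
proposition.
\end{proof}

Now we prove Theorem~\ref{main}. Let $x,y\in PH^*(\X)$, and choose
representatives $\eta,\eta'$ as in Lemma~\ref{L2}. Let $x_0,y_0$ be the classes of
$\av(\eta),\av(\eta')$. They are tautological by Proposition~\ref{tautring}. The
invariant pairing $\tr(uu')$ identifies $U$ with $U^*$. So we can apply
Proposition~\ref{mixing} to the homogeneous components of $\eta$ and $\eta'$.
With Eq.~\eqref{pairing}, it gives
$$\epsilon(xy)=\epsilon(x_0y_0).$$
If $y$ is tautological we can choose $\eta'$ invariant, and then $y_0=y$. By the
definition of the projection, it follows that $x_0=\taut(x)$. In the same way
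$y_0=\taut(y)$. Thus, for all $x,y\in PH^*(\X)$,
\begin{equation}\label{key}
\epsilon(xy)=\epsilon(\taut(x)\,\taut(y))=\epsilon(\taut(x)\,y).
\end{equation}
The equality of the first and last terms, for all $y$, is Eq.~\eqref{kill} by
Poincar\'e duality on $\overline\X$. The isomorphism in (b) follows because the
pairing on $RH^*(\X)$ is perfect. Finally, let $t$ be tautological. We apply
Eq.~\eqref{key} to $x$ and $yt$, and then use the definition of $\taut(y)$. This
gives
$$\epsilon(xyt)=\epsilon(\taut(x)\,y\,t)=\epsilon(\taut(x)\,\taut(y)\,t).$$
Since $t$ is arbitrary, Eq.~\eqref{hom} follows. This completes the proof of
Theorem~\ref{main}.

\Rem Writing an invariant form as an average of sub-Shimura varieties, or of
leaves of a homogeneous foliation, is an idea familiar from \cite{Ve} and
\cite{TT}. The foliation of $S$ used here is the isoperiodic foliation of the
Hodge bundle, cf.~\cite{Mc}. The point of the proof is that the centralizer of
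$H$ is not compact. This turns an equidistribution statement into an exact
identity.

\subsection{Proof of Corollary \ref{curves}}\label{Sec32}
The kernel of $H^*(\Mb_{g,n},\Q)\to H^*(M^{ct}_{g,n},\Q)$ consists of pushforwards
from $\Mb_{g-1,n+2}$, where $\lambda_g$ restricts to zero. So the two sides of the
asserted identity do not depend on the extensions.

Pull $x$ back to level $3$. Choose a smooth projective variety $M$ with a
generically finite surjection $p:M\to\Mb_{g,n}$, and a morphism $q$ from $M$ to the
level $3$ space $\overline\X$ which lifts $\aj$ over the curves of compact type.
Such an $M$ exists: take a cover on which the level structure is trivialized, and
resolve the resulting rational map. An abelian scheme has at most one
semi-abelian extension over a normal base. Hence $q^*\lambda_g=p^*\lambda_g$.
Applying $p_*q^*$ to Eq.~\eqref{kill}, we get
$$\lambda_g\cdot p_*q^*\overline x=\lambda_g\cdot p_*q^*\overline{\taut(x)} .$$
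After division by $\deg p$, the second factors are extensions of $\aj^*x$ and
$\aj^*\taut(x)$. This proves the identity.

The pullbacks of the theta and Poincar\'e classes are combinations of $\psi$
classes and boundary divisors \cite{Ha}. So $\aj^*\taut(x)$ is a polynomial in
these divisors and the $\lambda_j$. Its integral against
$\lambda_g\prod\psi_i^{d_i}$ is a sum of products of Hodge integrals, which
proves (a). Statement (b) follows by multiplying the identity by a tautological
class and integrating.

\section{Proof of Theorem \ref{bezout}}\label{Sec4}
In this section $s=0$. For a strict partition $\mu$ with parts at most $g$, let
$S_\mu\subset\LG_g$ be the Schubert variety of codimension $|\mu|$. Let
$\sigma_\mu$ be its class, and let $s_\mu$ be the invariant form on $\HH_g$
corresponding to it under \eqref{dual}. We also write $\sigma_\mu$ for the class of
$s_\mu$ in $RH^*(A)$. We use the following standard facts.

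The classes $\sigma_\nu$ with parts at most $g-1$ form a basis of
$H^*(\LG_{g-1})$, and this space has dimension $e$. The dual basis is given by the
$\sigma_{\nu^\vee}$, where $\nu^\vee$ is the complement of $\nu$ in
$\{1,\dots,g-1\}$. Products of Schubert classes have nonnegative coefficients.
Finally, $\sigma_g\sigma_\nu=\sigma_{(g,\nu)}$ in $H^*(\LG_g)$.

Let $Y\subset A$ be a subvariety, and let $\overline Y$ be a resolution of its
closure in $\overline A$ with normal crossing boundary. For a smooth closed form
$\xi$ on $\overline Y$, we have
\begin{equation}\label{intY}
\int_{\overline Y}\xi\,\lambda_g\,\sigma_\nu=\int_Y\xi\wedge\chi\wedge s_\nu
=\int_Y\xi\wedge s_{(g,\nu)} .
\end{equation}
Indeed, bounded forms on $A$ have Poincar\'e growth on $\overline Y$, so
$\int_Yd(\xi\wedge\phi\wedge s_\nu)=0$; see the end of Appendix A.1.

\subsection{Positivity of the Schubert forms}\label{Sec41}
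For $z\in\HH_g$, let $\mathcal P_\mu(z)$ be the set of tangent spaces
$T_z(\gamma S_\mu)$, where $\gamma\in\Sp_{2g}(\C)$ and $z$ is a smooth point of
$\gamma S_\mu$. For $P\in\mathcal P_\mu(z)$, let $n_P$ be the wedge product of a
basis of complex linear forms vanishing on $P$. The restriction of $n_P$ to a
complex subspace $T\subset T_z\HH_g$ is nonzero if and only if $T$ is transverse
to $P$.

\begin{Lem}\label{positive}
Let $T\subset T_z\HH_g$ be a complex subspace of dimension $k+|\mu|$, and let
$\alpha$ be a form of type $(k,0)$ on $T$. Then
$i^{k^2}\alpha\wedge\overline\alpha\wedge s_\mu|_T$ is a nonnegative multiple of the
volume form. It is zero if and only if $\alpha\wedge n_P|_T=0$ for all
$P\in\mathcal P_\mu(z)$.
\end{Lem}
\begin{proof}
By $G$-invariance we may take $z=o$. The $G^c$-invariant representative of
$\sigma_\mu$ is the average of the currents of integration over $uS_\mu$,
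$u\in G^c$. Equivalently, it is the pushforward of the Haar form under the
submersion $G^c\times S_\mu^{sm}\to\LG_g$. Integrating over the fiber at $o$ gives
$$s_\mu|_o=\int i^{|\mu|^2}\,n_{P(u)}\wedge\overline{n_{P(u)}}\ d\rho(u),
\qquad P(u)=T_o(uS_\mu).$$
Here the $n_{P(u)}$ have norm one, and $\rho$ is a smooth positive measure on the
manifold of those $u\in G^c$ with $o\in uS_\mu^{sm}$. This proves nonnegativity. It
also shows that equality holds if and only if $\alpha\wedge n_{P(u)}|_T=0$ for all
such $u$.

This condition on $P$ is Zariski closed, and the set of the $P(u)$ is stable
under $K$. So the condition then holds on their orbits under the complexification
$K_\C$. These orbits make up $\mathcal P_\mu(o)$. Indeed
$\Sp_{2g}(\C)=Q\,G^c$, where the stabilizer $Q$ of $o$ acts on the tangent space
through $K_\C$.
\end{proof}

\subsection{The projection of a subvariety}\label{Sec42}
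We write $\widetilde Y$ for the inverse image in $\HH_g$ of a subvariety $Y$. We
need the following case of the Ax--Schanuel theorem of Mok, Pila and Tsimerman
\cite[Theorem 1.1]{MPT}. Let $W\subset\LG_g$ be a subvariety with
$\codim W\geq\dim Y$. Then every positive dimensional component of
$\widetilde Y\cap W$ maps into a proper weakly special subvariety of $A$.

The adjoint group of $\mathrm{GSp}_{2g}$ is simple. So a weakly special
subvariety through a Hodge generic point is that point or all of $A$. We conclude:
\begin{equation}\label{AS}
\mbox{if $\codim W\geq\dim Y$, every Hodge generic point of
$\widetilde Y\cap W$ is isolated in it.}
\end{equation}
Recall also that the Hodge generic points of a Hodge generic subvariety form the
complement of a countable union of proper subvarieties. In particular they are
dense.

\begin{Prop}\label{coefficients}
Let $Y\subset A$ be a subvariety of codimension $c\leq e$, and write
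$$\taut[Y]=\sum_{|\nu|=c}a_\nu\sigma_\nu$$
in the Schubert basis of $H^*(\LG_{g-1})$. Then all $a_\nu\geq0$.
\begin{enumerate}[(a)]
\item If $Y$ is Hodge generic, then $\int_Ys_\mu>0$ for every $\mu$ with
$|\mu|=\dim Y$, and all $a_\nu>0$.
\item If $c<g$, then $\taut[Y]\neq0$.
\end{enumerate}
\end{Prop}
\begin{proof}
By Proposition~\ref{tautring} and Eq.~\eqref{intY}, the coefficient $a_\nu$ is a
positive multiple of $\int_Ys_{(g,\nu^\vee)}$. This is nonnegative by
Lemma~\ref{positive} with $k=0$.

(a) By the same lemma, it suffices to find one transverse intersection point of
$\widetilde Y$ with a translate of $S_\mu$. Choose a smooth Hodge generic point
$z\in\widetilde Y$ and a translate $\gamma S_\mu$ which is smooth at $z$. Consider
the holomorphic map
$$\{(\gamma',z')\in\Sp_{2g}(\C)\times\widetilde Y^{sm}\ :\
z'\in\gamma'S_\mu^{sm}\}\longrightarrow\Sp_{2g}(\C).$$
Its source is a manifold of the same dimension as its target. By \eqref{AS}, the
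point $(\gamma,z)$ is isolated in its fiber. So the Jacobian determinant is not
identically zero. At a point where it is nonzero, $\gamma'S_\mu$ is transverse to
$\widetilde Y$.

(b) Let $z\in\widetilde Y$ be a smooth point and let $L$ be the corresponding
Lagrangian subspace. The cotangent space of $\HH_g$ at $z$ is $\mathrm{Sym}^2L$.
The conormal spaces of the elements of $\mathcal P_{(g)}(z)$ are the subspaces
$v\cdot L$ with $0\neq v\in L$. Let $C\subset\mathrm{Sym}^2L$ be the conormal space
of $\widetilde Y$. Then $\dim\mathbb P(C)\leq g-2$, and each point of
$\mathbb P(C)$ has at most two linear factors up to scalars. So a general
$v\in\mathbb P(L)=\mathbb P^{g-1}$ satisfies $C\cap v\cdot L=0$. This means that
$T_z\widetilde Y$ is transverse to an element of $\mathcal P_{(g)}(z)$.

Put $k=\dim Y-g\geq0$. The form $s_1$ is a K\"ahler form. So on $T_z\widetilde Y$
its $k$th power is a positive combination of forms
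$i^{k^2}\alpha\wedge\overline\alpha$, with $\alpha$ running through a basis. By
Lemma~\ref{positive}, the form $s_1^k\wedge s_{(g)}$ is positive on $Y^{sm}$. Hence
$\epsilon([Y]\lambda_1^k)>0$.
\end{proof}

\subsection{From the homomorphism property to intersections}\label{Sec43}
For (a) of Theorem~\ref{bezout}, we may assume $N\geq3$, after replacing each $Y_i$
by a component of its inverse image at a higher level. Let $k_i=\codim Y_i$. By
Proposition~\ref{coefficients}, the class $\taut[Y_0]$ is nonzero and has
nonnegative coefficients. For $i\geq1$ there is $\delta_i>0$ such that
$\taut[Y_i]-\delta_i\sigma_1^{k_i}$ has nonnegative coefficients. Put
$k=e-\sum_{i\geq0}k_i$. Theorem~\ref{main} and the nonnegativity of the structure
constants give
$$\epsilon\Big(\lambda_1^k\prod_{i=0}^r[Y_i]\Big)
=\epsilon\Big(\sigma_1^k\prod_{i=0}^r\taut[Y_i]\Big)
\geq\delta_1\dots\delta_r\ \epsilon\big(\sigma_1^{e-k_0}\,\taut[Y_0]\big)>0 .$$
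The last inequality holds because $\sigma_1$ is ample on $\LG_{g-1}$. So the product
of the classes $[Y_i]$ is nonzero in $H^*(A,\Q)$. It is supported on the
intersection of the $Y_i$, which is therefore not empty.

For (b), the irreducible components of the inverse image of $Y$ are Hodge generic
and have the same codimension as $Y$. Any two of them meet by (a), so the inverse
image is connected. It is a Galois covering of $Y$ with group $\Sp_{2g}(\Z/N)$. If
$Y$ is normal, the covering is normal and connected, hence irreducible. This is
the surjectivity of the monodromy.

For (c), let $j:Y\to A$ be the inclusion, $c=\codim Y$, and $k=e-2c-1\geq0$. Let
$\alpha$ be a holomorphic $1$-form on $\overline Y$. The class $j_*\alpha$ is pure
and has odd degree, so its projection is zero. By the self-intersection formula,
$j_*\alpha\cdot j_*\overline\alpha=j_*(\alpha\overline\alpha)\cdot[Y]$. Using
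Eq.~\eqref{key} twice, we obtain
\begin{equation}\label{barth}
0=\epsilon\big(j_*\alpha\cdot j_*\overline\alpha\cdot\lambda_1^k\big)
=\int_{\overline Y}\alpha\,\overline\alpha\,\lambda_g\,\lambda_1^k\,\taut[Y].
\end{equation}
By Proposition~\ref{coefficients}, the class $\lambda_1^k\,\taut[Y]$ is a nonzero
nonnegative combination of Schubert classes of degree $e-c-1$. Choose one of them,
$\sigma_\nu$, which has a positive coefficient. Put $\mu=(g,\nu)$, so that
$|\mu|=\dim Y-1$. Eqs.~\eqref{intY} and \eqref{barth} and Lemma~\ref{positive} show
that
$$\alpha\wedge n_P|_{T_z\widetilde Y}=0\qquad
\mbox{for all $z\in\widetilde Y$ and all $P\in\mathcal P_\mu(z)$.}$$
So every holomorphic $1$-form on $\overline Y$ vanishes along every curve in which
$\widetilde Y$ meets a translate of $S_\mu$ transversally.

Such curves exist. Indeed $\sigma_\mu\sigma_1$ is a nonzero sum of Schubert
classes, so $s_\mu|_Y\neq0$ by Proposition~\ref{coefficients}(a), and
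Lemma~\ref{positive} provides a transverse intersection. Transversality is an open
condition. So we can choose the curve to pass through a Hodge generic point. The
Albanese map of $\overline Y$ is constant along it. If this map were not constant,
the germ of the curve would lie over a subvariety $Y'\subset Y$ with
$\dim Y'\leq\dim Y-1=|\mu|$. This contradicts \eqref{AS} for $Y'$. Hence the
Albanese map is constant, and $\overline Y$ has no nonzero holomorphic $1$-form.
This completes the proof of Theorem~\ref{bezout}.

\section{More remarks}
The bound in Theorem~\ref{bezout}(a) is sharp for $g=2$. Igusa's cusp form
$\chi_{10}$ vanishes exactly on the locus of products. There the cusp form
$\chi_{12}$ is a nonzero multiple of $\Delta(\tau_1)\Delta(\tau_2)$, which has no
zero. So distinct members of the pencil spanned by $\chi_{10}^6$ and $\chi_{12}^5$
are disjoint in $\A_2$. The components of two very general members are Hodge
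generic, and their codimensions add up to $2=e+1$. We do not know whether the
bound is sharp for larger $g$.

The proof of Theorem~\ref{main} identifies $\taut$ with the averaging of
square-integrable forms. A Hecke correspondence $T$ on $\A_g(N)$ multiplies the
average of a form by $\deg T$. Hence
$$\epsilon(Tx\cdot y)=\deg T\cdot\epsilon(xy)$$
for all pure classes $x,y$. In other words, once $\lambda_g$ is inserted, the
intersection numbers of Hecke translates are equidistributed with no error term.

The homomorphism property holds for Chow groups because $\taut$ factors through
cohomology. Eq.~\eqref{kill}, on the other hand, is proved here only in
cohomology, and we do not know whether it holds in the Chow ring. One may also ask
whether $\lambda_g\cdot H^*(\Mb_{g,n},\Q)$ consists entirely of tautological
classes. Corollary~\ref{curves} proves this for the classes coming from
Abel--Jacobi maps. Our argument does not extend to the others, because the flow
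$\Phi_t$ does not preserve the Torelli locus.

\section*{Appendix}
\subsection*{A.1 Proof of Lemma \ref{compact}}
We modify the Chern connection near the cusps, in the spirit of the patched
connections of Goresky and Pardon \cite{GPa}. It is enough to treat the dual
bundle $\E^*$, whose top Chern form is $(-1)^gc_g$. Its fiber at $J\in\HH_g$ is the
complex vector space $(V,J)$. Let $\nabla$ be its Chern connection.

Let $F\subset V$ be an isotropic subspace. Since $\omega(v,Jv)>0$ for $v\neq0$, we
have $F\cap JF=0$. So a real basis of $F$ is a complex frame of the subbundle
$F+JF$ over $\HH_g$. Define a connection $\nabla^F$ as a direct sum. On $F+JF$ take
the connection for which the vectors of $F$ are parallel. On the orthogonal
complement take the projection of $\nabla$. In particular $\nabla^0=\nabla$. The
tensor $\nabla^F-\nabla$ depends $G$-equivariantly on the pair $(J,F)$, and $G$ acts
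transitively on the pairs with given $\dim F$. Hence this tensor and its covariant
derivative are bounded, uniformly in $F$.

For $0<t\leq1$, let $F_t(J)$ be the real span of the vectors $v\in\Lambda$ with
$|v|_J<t$. It is isotropic, because $\omega$ is integral on $\Lambda$ and
$|\omega(v,w)|\leq|v|_J|w|_J$. It increases with $t$. Put $t_l=16^{-l}$. For every
$J$ there is $l\in\{0,\dots,g\}$ with $F_{t_{l+1}}(J)=F_{t_l}(J)$, since the
dimensions lie between $0$ and $g$. Let $E_F$ be the set of those $J$ for which
this holds, for some such $l$, with common value $F$. The sets $E_F$ cover $\HH_g$,
and $\gamma E_F=E_{\gamma F}$ for $\gamma\in\Gamma$.

Choose $r>0$ such that the norms at two points at distance less than $r$ differ by
a factor at most $2$. Let $O_F$ be the $r$-neighborhood of $E_F$. If $J'$ is at
distance less than $r$ from $J\in E_F$, and $l$ is as above, then
$$F=F_{t_{l+1}}(J)\subset F_{4t_{l+1}}(J')\subset F_{t_l}(J)=F .$$
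So $F=F_{4t_{l+1}}(J')$. This has three consequences. The family $\{O_F\}$ is
locally finite. The subspaces $F$ with $J'\in O_F$ form a chain with at most $g+1$
members. And on $O_0$ the nonzero lattice vectors have length at least $4t_{g+1}$,
so the image of $O_0$ in $A$ is relatively compact by Mahler's criterion.

Convolve the characteristic function of the $r/3$-neighborhood of $E_F$ with a
fixed nonnegative smooth radial kernel of mass one and radius $r/3$. The result
equals $1$ on $E_F$, has support in $O_F$, and has gradient bounded independently
of $F$. Dividing by the sum of these functions, we get a $\Gamma$-equivariant
partition of unity $\{\rho_F\}$ with uniformly bounded gradients. Set
$$\nabla'=\sum_F\rho_F\nabla^F .$$
This connection descends to $A$. The tensor $\nabla'-\nabla$ and its covariant
derivative are bounded, and so is the curvature of $\nabla$. The Chern--Simons
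form comparing the top Chern forms of $\nabla$ and $\nabla'$ is a polynomial in
these three tensors. Hence it is bounded.

Consider a point outside the support of $\rho_0$. The subspaces $F$ for which the
support of $\rho_F$ contains this point form a chain. Its smallest member $F'$ is
nonzero. Near the point, each vector of $F'$ is parallel for every $\nabla^F$ which
occurs in the sum, and hence for $\nabla'$. So the curvature of $\nabla'$ has zero
determinant there. Thus the top Chern form of $\nabla'$ has compact support in $A$.
This gives $\phi$ and $\chi$.

It remains to identify the class of $\chi$. By the Schwarz lemma, a holomorphic map
from a product of discs and punctured discs to $A$ pulls the invariant metric back
to a form bounded by a multiple of the Poincar\'e metric. So bounded forms on $A$
have Poincar\'e growth along the boundary of $\overline A$, and also along the
boundary of the varieties $\overline Y$ of Sect.~\ref{Sec4}. We now use two results
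of Mumford \cite[\S1 and Theorem 3.1]{Mu}. If a form and its differential have
Poincar\'e growth, then they are integrable, and $d$ commutes with passing to
currents. And the current defined by $c_g$ represents $\lambda_g$ on $\overline A$.
Applying the first result to $\phi$, we see that $\chi=c_g-d\phi$ also represents
$\lambda_g$.

\subsection*{A.2 Proof of Lemma \ref{L2}}
Let $\U^q$ be the part of $\U$ of exterior degree $q$. The summand
$H^p(A,\U^q)$ of $H^{p+q}(\X,\C)$ is the eigenspace on which fiberwise
multiplication by $2$ acts as $2^q$. The pure cohomology is the part of lowest
weight of the mixed Hodge structure, so it is stable under this action. We may
therefore assume that the given class $x$ lies in $H^p(A,\U^q)$.

Let $A^*$ be the Satake compactification and $f:\overline\X\to A^*$ the natural
map. By the decomposition theorem \cite{BBD}, the complex $Rf_*\C$ is the direct
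sum of shifts of the intersection complexes of the local systems $\U^{q'}$ and of
a complex supported on $A^*\setminus A$. Over $A$ this splits the Leray filtration.
Decompose an extension $\overline x$ accordingly and restrict it to $\X$. The
boundary summand restricts to zero. The Leray filtration does not depend on its
splitting, and $x$ is its own image in the graded piece $H^p(A,\U^q)$. Hence $x$
lies in the image of
$$IH^p(A^*,\U^q)\longrightarrow H^p(A,\U^q).$$

By the theorem of Looijenga \cite{Lo} and Saper--Stern \cite{SS}, the intersection
complex of $\U^q$ is quasi-isomorphic to the complex of fine sheaves on $A^*$ whose
sections are the smooth $\U^q$-valued forms which, together with their
differentials, are locally square-integrable near each point of $A^*$. Over $A$
this quasi-isomorphism is the de Rham isomorphism. Since $A^*$ is compact, $x$ is
represented by a smooth closed square-integrable form.

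\end{document}
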